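\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{algorithm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Hel}{\mathsf{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calB}{\mathcal{B}}

\title{Beating BPTree: Tight Bounds for Heavy Hitters\\ in Insertion Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $f_i$ be the number of times that item $i\in[n]$ occurs in an insertion-only stream, and let $F_2=\sum_if_i^2$. The $\ell_2$-heavy hitters are the items with $f_i\ge\eps\sqrt{F_2}$. CountSieve finds them with $O(\eps^{-2}\log\frac1\eps\log n\log\log n)$ bits of space, and its successor BPTree with $O(\eps^{-2}\log\frac1\eps\log n)$ bits. Whether the output size $O(\eps^{-2}\log n)$ can be attained has remained open.

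We show that the space complexity of the problem is
\[\Theta\Bigl(\eps^{-2}\bigl(\log n+\log\tfrac1\eps\,\log\log n\bigr)\Bigr)\]
bits for $n^{-1/2+\Omega(1)}\le\eps\le1/2$. In particular:
\begin{enumerate}
\item $O(\eps^{-2}\log n)$ bits suffice whenever $\log\frac1\eps=O(\log n/\log\log n)$. The algorithm needs no assumption on the order of the stream, no knowledge of $F_2$, and no random oracle.
\item They do not suffice in the rest of this range. For $\eps=n^{-1/4}$, say, the complexity is $\Theta(\eps^{-2}\log n\log\log n)$.
\end{enumerate}
\end{abstract}

\section{Introduction}

A streaming algorithm reads a long sequence of items once, and must answer questions about it from a small memory. Asking for the frequent items is among the oldest of these questions. It is also a step in many algorithms for norm estimation and sampling.

The input is a sequence $p_1,\ldots,p_m\in[n]$ with $m\le n^{O(1)}$. Write $f_i$ for the frequency of item $i$ and $F_2=\|f\|_2^2$. In the \emph{$\ell_2$-heavy hitters problem} one must output, with probability at least $2/3$, a list that contains every $i$ with $f_i\ge\eps\sqrt{F_2}$ and no $i$ with $f_i\le\frac\eps2\sqrt{F_2}$. For the weaker $\ell_1$ version, with threshold $\eps m$, the algorithm of Misra and Gries~\cite{mg} uses $O(\eps^{-1}\log n)$ bits, which is what it takes to write the answer down. The analogous target for $\ell_2$ is $O(\eps^{-2}\log n)$.

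CountSketch~\cite{ccf} uses $O(\eps^{-2}\log^2n)$ bits, and this is optimal if items can be deleted~\cite{jst}. Braverman, Chestnut, Ivkin, and Woodruff~\cite{sieve} showed that insertion streams are easier: their CountSieve uses $O(\eps^{-2}\log\frac1\eps\log n\log\log n)$ bits. With Nelson and Wang they then gave BPTree~\cite{bptree}, whose $O(\eps^{-2}\log\frac1\eps\log n)$ bits are, to our knowledge, the best previous bound. Both algorithms find a given heavy hitter with constant probability, and they are repeated $\log\frac1\eps$ times in order to find all of them. For polynomially small $\eps$, neither improves on CountSketch.

The cost of the repetitions has been avoided under assumptions on the order of the stream. For $\eps^2=\Omega(2^{-\sqrt{\log n}})$, M.~Braverman, Garg, and Woodruff~\cite{bgw} achieve $O(\eps^{-2}\log n)$ bits on randomly ordered streams. Velusamy and Yu~\cite{vy} achieve the same when only the heavy hitters are placed randomly, given a random oracle and an advance estimate of $F_2$. In the other direction, tight lower bounds are now known for estimating $F_2$~\cite{bz,swz}, but for heavy hitters we know of none beyond the size of the output.

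\subsection{Our Contributions}

We determine the space complexity up to a constant factor.

\begin{theorem}[$\ell_2$-Heavy Hitters]\label{thm:main}
For every $0<\eps\le1/2$, the $\ell_2$-heavy hitters problem can be solved in one pass over an insertion-only stream with
$O\bigl(\eps^{-2}(\log n+\log\frac1\eps\log\log n)\bigr)$
bits, stored random bits included. In the same space one can compute estimates that, with probability at least $2/3$, satisfy $f_i-\eps\sqrt{F_2}\le\hat f_i\le f_i$ for all $i\in[n]$.
\end{theorem}

\begin{theorem}[Lower Bound]\label{thm:lower}
Fix $\gamma>0$ and let $n^{-1/2+\gamma}\le\eps\le1/2$. Every one-pass algorithm for $\ell_2$-heavy hitters on insertion-only streams of length at most $n$ uses
$\Omega\bigl(\eps^{-2}(\log n+\log\frac1\eps\log\log n)\bigr)$
bits, even if it has free access to a random oracle.
\end{theorem}

Our concern is space alone. We do not claim the fast updates or the tail guarantee of BPTree, and we have not optimized constants.

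Here is the idea of the algorithm. Let $k=\eps^{-2}$, and suppose that we know $T=\eps\sqrt{F_2}$. Sample each update with probability $1/T$, and go on counting its item for as long as it keeps the pace of a heavy hitter. An item of frequency $f_i$ is sampled about $f_i/T$ times and is held for about an $f_i/T$ fraction of the stream. So $O(k)$ counters are in use on average, and each heavy hitter is caught with constant probability. This is a form of sample-and-hold~\cite{ev}; see~\cite{bo,jwz} for related uses beyond $\ell_1$. We still need $\log k$ repetitions, so we shrink each counter to $O(\log\log n)$ bits. To do so we follow the sample-and-check method of~\cite{bgw,vy} (see also~\cite{needle}), which is the closest earlier work. From it we take three devices: tying the time at which an item is sampled to its hash value, keeping only a short fingerprint and a rough age, and sharing a few full-size registers among many counters.

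An adversarial order creates three new difficulties. First, there is no natural measure of pace. We build a \emph{clock} that spreads $F_2$ evenly over time at all scales, in very little space. Second, a heavy hitter may arrive in bursts. We catch these with short-lived exact counters, and smooth them out in the analysis with a queue. Third, a heavy hitter may arrive just when the memory is crowded. We keep a separate table for each rate of arrival, and bound the collisions by a packing argument.

For the lower bound, we hide the heavy hitters among decoys that imitate them for random lengths of time, on $L\approx\log n/\log\log n$ scales. We follow two divergences between the memory with and without one additional item. The reverse Kullback--Leibler divergence can only decrease as the scale grows, so on most scales it barely changes. On such a scale the algorithm must either remember decoys long after they have ended, or keep likelihood ratios as large as $L^{\Omega(1)}$. The forward divergence charges $\Omega(\log L)$ bits per tracked decoy for either choice. The use of Hellinger distance goes back to~\cite{bjks,jayram}, and the summing of information over time scales to~\cite{bgw,bz}. Making the heavy item absent from part of the stream, to force a small failure probability, is as in~\cite{kpw,swz}. The pigeonhole over scales resembles the $\log\log n$ lower bound for growing Bloom filters~\cite{psw}.

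\paragraph{Outline}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:alg} proves Theorem~\ref{thm:main}, except for the construction of the clock, which is in Section~\ref{sec:clock}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and can be read on its own.

\subsection{Preliminaries}\label{sec:prelim}

\begin{table}[t]
\centering
\begin{tabular}{|l|l||l|l|}\hline
$\lambda$ & least power of two $\ge\log_2n$ & $T$ & frequency threshold\\\hline
$k$ & bound on $F_2/T^2$ & $\sigma$ & slack of the clock\\\hline
$W=\lambda^5$ & tokens per item & $V=\lambda^6$ & patience of a probe\\\hline
$q_I=\min(1,\lambda^7/|I|)$ & marking probability & $\theta_I=\max(1,|I|/\lambda^{30})$ & target of a probe\\\hline
\end{tabular}
\caption{Parameters for Sections~\ref{sec:alg} and~\ref{sec:clock}.}\label{tab}
\end{table}

We assume that $n$ is large. An algorithm may toss fresh coins, and is charged for those that it stores. Let $f^{(t)}$ be the frequency vector after $t$ updates. Since frequencies are nonnegative, the second moment is superadditive: the second moments of disjoint segments of a stream sum to at most that of the stream.

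We use two known sketches. The AMS sketch~\cite{ams} estimates $F_2$ within a factor of two, with probability $1-\delta$, in $O(\log n\log\frac1\delta)$ bits. The tracker of~\cite{bptree} uses the same space and gives estimates $\hat F^{(t)}$ such that, for any fixed $t_1$, with probability $1-\delta$,
\begin{equation}\label{eq:track}
\bigl|\hat F^{(t)}-\|f^{(t)}\|_2^2\bigr|\le\tfrac1{100}\|f^{(t_1)}\|_2^2\qquad\text{for all }t\le t_1.
\end{equation}

Our clock assigns nondecreasing integers, called \emph{ticks}, to the updates. For an interval $J$ of ticks, $f_i(J)$ counts the occurrences of $i$ with tick in $J$, and $F_2(J)=\sum_if_i(J)^2$. A \emph{dyadic interval} has the form $I=[a2^j,(a+1)2^j)$. We write $I^+$ for the next interval of the same length, and $I^*$ for $I$ extended by $4|I|$ ticks on each side. If $J\subseteq I$, then $J^*\subseteq I^*$ and $J\cup J^+\subseteq I\cup I^+$.

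Consider any sequence of points with nondecreasing ticks, and a real $a>0$. A point $o$ with tick $t_o$ \emph{$a$-lags at} $t\ge t_o$ if fewer than $(t-t_o+1)/a$ points, counting from $o$ itself onward, have tick at most $t$. The following are discrete forms of the rising sun lemma and the Hardy--Littlewood inequality.

\begin{lemma}[Covering]\label{lem:cover}
\emph{(a)} For an interval $J$, at most $|J|/a$ points in $J$ $a$-lag at some tick of $J$.
\emph{(b)} If there are $N$ points, then the union of all intervals that contain on average at least $\rho$ points per tick has at most $2N/\rho$ ticks.
\end{lemma}
\begin{proof}
For (a), take the first such point $o$ and a tick $t\in J$ at which it lags. Remove the points from $o$ through tick $t$, and repeat. The intervals $[t_o,t]$ are disjoint, and each accounts for fewer than $(t-t_o+1)/a$ points. For (b), a minimal subfamily with the same union covers each tick at most twice.
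\end{proof}

\section{$\ell_2$ heavy hitters algorithm}\label{sec:alg}

The main subroutine is called Trial. It receives powers of two $k$ and $T$, with $4\le k=O(n)$ and $W\le T\le n^{O(1)}$, and a stream with $F_2\le kT^2$. It should report a given item, with constant probability, by the time of the item's $T$th occurrence. The other parameters are in Table~\ref{tab}.

Trial measures time with its own clock. An update with tick $t$ is \emph{balanced} if
\[F_2([t-r,t+r])\le\sigma rkT/W\qquad\text{for all integers }r\ge1.\]

\begin{lemma}[Clock Correctness]\label{lem:clock}
Suppose that $F_2\le kT^2$. Ticks can be assigned online, starting from $0$, so that with probability at least $0.99$ the last tick $t^*$ satisfies $t^*+1\le WT/1000$, and each fixed update is balanced with probability at least $0.999$. If $k\ge\lambda^3$, this takes $O(\lambda^3)$ bits with $1\le\sigma=O(1)$. Otherwise it takes $O(\lambda)$ bits with $1\le\sigma=O(\sqrt\lambda)$.
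\end{lemma}

The proof is in Section~\ref{sec:clock}. Trial stops if the clock passes $WT/1000$, so in this section all dyadic intervals lie in the \emph{root} interval $[0,WT)$. They have $O(\lambda)$ different lengths. Call a dyadic interval $I$ \emph{calm} if $F_2(I^*)\le9\sigma|I|kT/W$. The root is calm, and so is every $I$ for which $I^*$ contains a balanced update.

\subsection{Description of Trial}

Each item $i$ has $W$ \emph{tokens} $y\in\{i\}\times[W]$, and we write $f_y$ for $f_i$. A 3-wise independent hash function gives each token a uniformly random triple
\[(u_y,g_y,b_y)\in[0,WT)\times[0,k\lambda^{300})\times[0,k_0),\]
its \emph{due tick}, \emph{fingerprint}, and \emph{slot}. Here $k_0=\Theta(k/\log k)$ is a power of two.

There are two kinds of exact counters, \emph{scouts} and \emph{probes}, and each kind has an array of $k_0$ slots. Such a counter stores a token, its starting tick, and the number of occurrences of the token's item from the starting one onward. A probe also stores a dyadic interval. Token $y$ uses only slot $b_y$, and an attempt to start a counter in an occupied slot does nothing.

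The compressed counters are called \emph{records}. A record has a \emph{label} $(I,g)$, which is a dyadic interval and a fingerprint, and a \emph{value} $v$. A scout that lasts until its due tick becomes a record, and probes then keep the value up to date. Values are always rounded down to a multiple of $1/q_I$ and capped at $\lambda|I|$.

For each power of two $1\le w\le\lambda W$ there is a table of $B_w$ cells. Here $B_w$ is the least power of two that is at least $\max(1,C_0\sigma k/\sqrt w)$, for a large constant $C_0$. Note that $B_w\ge k/\lambda^3$. Whenever a record is created or changed, it is filed anew. If $v<|I|/W$, it is discarded. Otherwise its \emph{class} is the $w$ with $w\le vW/|I|<2w$, and it goes to cell $g\bmod B_w$ of table $w$. If two records meet in a cell, the one with the shorter interval is \emph{evicted}, with ties broken arbitrarily.

\begin{algorithm}[h]
\caption{Trial$(k,T)$.}\label{alg:trial}
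\smallskip
\textbf{On an occurrence of item $i$ at tick $t$:}
\begin{enumerate}[1.]\itemsep0pt
\item Increment the scouts and probes of $i$. Then do steps 2 and 3 for each token $y$ of $i$.
\item If $t\le u_y$, then with probability $2^{-\lfloor\log_2(u_y-t+1)\rfloor}$ try to start a scout for $y$.
\item For each dyadic $I$ with $u_y\in I$ and $t\in I\cup I^+$, \emph{mark} the occurrence for $(y,I)$ with probability $q_I$. If it is marked and some record has label $(I,g_y)$, try to start a probe for $(y,I)$.
\end{enumerate}
\textbf{As soon as a counter reaches its target:}
\begin{enumerate}[1.]\itemsep0pt\setcounter{enumi}{3}
\item A scout with count $T/16$ reports its item and is dropped.
\item A probe for $(y,I)$ with count $\theta_I$ adds $1/q_I$ to each record labeled $(I,g_y)$ and is dropped. If one of these records now has value at least $T/16$, report the item of $y$.
\end{enumerate}
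\textbf{At the end of each tick $t$, including those that the clock skips:}
\begin{enumerate}[1.]\itemsep0pt\setcounter{enumi}{5}
\item Drop a scout with count $c$ and starting tick $t_0$ if $2c<t-t_0+1$. Drop a probe if $Vc<t-t_0+1$, or if $t$ is the last tick of its $I^+$.
\item \emph{Promote} each record for which $t$ is the last tick of $I^+$: replace $I$ by its dyadic parent.
\item Replace each scout with $u_y=t$ by a record with label $(I,g_y)$ and value $c$, where $c$ is its count, $u_y\in I$, and $|I|/2<c\le|I|$.
\end{enumerate}
\end{algorithm}

Algorithm~\ref{alg:trial} gives the rules. Each token creates at most one record. The current tick lies in $I\cup I^+$ for every record, so $I$ is determined by its length and $O(1)$ more bits. The part of $g$ that is not given by the cell takes $O(\log\lambda)$ bits, and so does the integer $vq_I\le\lambda^8$. There are $O(\sigma k+\log\lambda)$ cells. Apart from the clock, Trial therefore uses
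\begin{equation}\label{eq:space}
O(k\lambda/\log k+\sigma k\log\lambda)\text{ bits.}
\end{equation}

\subsection{Record correctness}

The clock is independent of the rest of Trial, and we now fix its outcome. We imagine that marks are drawn in advance for all pairs $(y,I)$ and all occurrences of the item of $y$. Let $A$ be a fixed set of these occurrences, and let $m_A$ of them be marked for $(y,I)$. By Chernoff's bound,
\begin{equation}\label{eq:marks}
|A|/2-O(|I|/V)\le m_A/q_I\le2|A|+O(|I|/V),
\end{equation}
except with an arbitrarily small inverse polynomial probability. Let $\calM$ be the event that~\eqref{eq:marks} holds for all $y$, all $I$, and all sets $A$ of consecutive occurrences. In Section~\ref{sec:load} we single out the \emph{usable} occurrences, which depend only on the clock, and we include the sets of consecutive usable occurrences in $\calM$ too. We may assume that $\Pr(\calM)\ge1-n^{-2}$.

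A token \emph{contributes} to a record if it creates the record or one of its probes adds to it. We need to show that records rarely have more than one contributor.

\begin{definition}
A token $y$ is a \emph{suspect for $I$} if $u_y\in I$ and $f_y(I^*)\ge|I|/\lambda^{36}$. It is \emph{confused at $I$} if, for some dyadic $J$ with $u_y\in J\subseteq I$, there is a suspect $z\ne y$ for $J$ with $g_z=g_y$.
\end{definition}

Let $E_y(I)$ be the union of the subintervals of $I^*$ in which the item of $y$ has on average at least $1/2$ an occurrence per tick. Lemma~\ref{lem:cover}(b) gives $|E_y(I)|\le4f_y(I^*)$.

\begin{lemma}[Record Correctness]\label{lem:record}
Consider a record with label $(I,g)$ and value $v\ge|I|/W$.
\begin{enumerate}[(a)]
\item Its latest contributor is a suspect for $I$ and has fingerprint $g$.
\item Suppose that $u_y\in I$, that $g_y=g$, and that $y$ is not confused at $I$. Then $y$ is the only contributor, and $u_y\in E_y(I)$. On $\calM$, the contributions total at most $2f_y(I^*)+O(|I|/V)$, and $f_y(I^*)\ge v/4$.
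\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose that $z$ contributed last, when the interval was $J\subseteq I$. Then $u_z\in J$ and $g_z=g$, and the scout or probe of $z$ saw at least $|J|/\lambda^{30}$ occurrences in $J^*$. The value has not grown since then, so $\lambda|J|\ge v\ge|I|/W$. Hence $f_z(I^*)\ge|I|/\lambda^{36}$.

(b) By (a), the latest contributor is $y$. If there were others, let $z$ be the last of them. Apply (a) just before the next contribution, when the interval was some $J\ni u_y$. It shows that $z$ is a suspect for $J$, so $y$ is confused, a contradiction. Thus $y$ created the record. Its scout counted $c$ occurrences in at most $2c\le2|I|$ ticks ending at $u_y$, so $u_y\in E_y(I)$.

By the same argument no other record ever has a label $(J,g)$ with $u_y\in J\subseteq I$. So probes for $(y,J)$ start only while this record has interval $J$. These periods are disjoint, and they follow the scout. Summing~\eqref{eq:marks} over them bounds the total. The error term is $O(v/\lambda)$, so $f_y(I^*)\ge v/4$.
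\end{proof}

\begin{lemma}[Rare Confusion]\label{lem:confuse}
Suppose that $F_2(I^*)\le\lambda^2kT|I|$, as is the case when $I$ is calm. The expected number of suspects for $I$ is at most $\lambda^{74}k$. Given $u_y\in I$ and any values of $g_y$ and $b_y$, the token $y$ is confused at $I$ with probability at most $\lambda^{-220}$. The latter bound still holds given the triple of one more token $y_0$, provided that $g_{y_0}\ne g_y$.
\end{lemma}
\begin{proof}
For any dyadic $J$, at most $\lambda^{72}F_2(J^*)/|J|^2$ items are frequent enough to supply a suspect for $J$. Each has $|J|/T$ tokens due in $J$ in expectation. This gives the first claim. By 3-wise independence, the probability of confusion is at most
\[\sum_{J\subseteq I}\frac{|J|}{|I|}\cdot\frac{\lambda^{72}F_2(J^*)}{T|J|}\cdot\frac1{k\lambda^{300}}.\]
For each of the $O(\lambda)$ lengths, superadditivity gives $\sum_JF_2(J^*)\le9F_2(I^*)$. So the sum is $O(\lambda^{-225})$.
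\end{proof}

\subsection{The load on the tables}\label{sec:load}

Fix an item $H$ that occurs at least $T$ times, and cut the stream off after its $T$th occurrence. Let $t^*$ be the last tick. An occurrence of $H$ is \emph{usable} if it is balanced and, among the occurrences of $H$, does not $V$-lag at any tick up to $t^*$. By Lemma~\ref{lem:clock} and Markov's inequality, with probability at least $0.9$ we have $t^*+1\le WT/1000$ and at most $T/50$ occurrences are unbalanced. Fix such a clock. By Lemma~\ref{lem:cover}(a) at most $T/\lambda$ occurrences lag, so at least $0.9T$ are usable.

Let the usable occurrences join a queue at their ticks. At the end of every tick, continuing past $t^*$, serve one occurrence if any is waiting. Let $\calB\subseteq[0,WT)$ be the set of \emph{busy} ticks, those at which one is served. Then $0.9T\le|\calB|\le T$. For $u\in\calB$, the \emph{run} of $u$ is the longest interval of busy ticks that ends at $u$. Let $N(u)$ count the usable occurrences in the run, and let $\nu(u,t]$ count those with ticks in $(u,t]$. The queue is empty before the run starts. So the length of the run is at most $N(u)$, and
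\begin{equation}\label{eq:queue}
|\calB\cap[u,t]|\le N(u)+\nu(u,t]\qquad\text{for }u\le t\le\infty.
\end{equation}

We will follow a token of $H$ that is due at some $u\in\calB$. The next definitions measure the competition that its record faces. Put
\[a_w(I)=\frac4T\sum_if_i(I^*)\,\one\Bigl[f_i(I^*)\ge\frac{w|I|}{4W}\Bigr].\]
Say that $u\in\calB$ is \emph{$w$-exposed to $I$} if $I$ is calm, $u\in I^*$, and $u$, as a point of $\calB$, $\frac W{32w}$-lags at some tick $t\le u+|I|$. Let $\Xi(u)$ be the sum of $a_w(I)/B_w$ over the pairs $(w,I)$ for which $u$ is $w$-exposed to $I$.

\begin{lemma}[Table Load]\label{lem:load}
If $C_0$ is large enough, then $\sum_{u\in\calB}\Xi(u)\le T/1000$.
\end{lemma}
\begin{proof}
We first prove a packing bound of Carleson type. Let $J$ be calm, and fix an item $i$. The dyadic $I\subseteq J$ of any one length satisfy $\sum_If_i(I^*)\le9f_i(J^*)$, and item $i$ counts toward $a_w(I)$ only if $|I|\le4Wf_i(J^*)/w$. Summing a geometric series over the lengths gives
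\begin{equation}\label{eq:pack}
\sum_{I\subseteq J}|I|\,a_w(I)=O\Bigl(\frac W{wT}F_2(J^*)\Bigr)=O\Bigl(\frac{\sigma k}w|J|\Bigr).
\end{equation}

Let $d(I)=W|\calB\cap I^*|/|I|$. By Lemma~\ref{lem:cover}(a), applied to an interval of length $10|I|$, the number of ticks that are $w$-exposed to $I$ is at most
\[\frac{|I|}W\min(d(I),320w)\le\frac{|I|}W\Bigl(1+\sum_{1\le2^j\le320w}2^j\,\one[d(I)\ge2^j]\Bigr).\]
Multiply by $a_w(I)$ and sum over the calm $I$. The term $1$ contributes $O(\sigma kT/w)$, by~\eqref{eq:pack} for the root. For each $j$, consider the maximal intervals among the calm $I$ with $d(I)\ge2^j$. They are disjoint, and by Lemma~\ref{lem:cover}(b) their total length is at most $18WT/2^j$. Applying~\eqref{eq:pack} to each of them shows that the $j$th term also contributes $O(\sigma kT/w)$. Since $w$ runs over powers of two,
\[\sum_{u\in\calB}\Xi(u)\le\sum_wO\Bigl(\frac{\sigma kT(1+\log w)}{wB_w}\Bigr)\le O\Bigl(\frac T{C_0}\Bigr)\sum_w\frac{1+\log w}{\sqrt w}=O\Bigl(\frac T{C_0}\Bigr).\qedhere\]
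\end{proof}

Call $u\in\calB$ \emph{good} if
\begin{enumerate}[(G1)]\itemsep0pt
\item $|\calB\cap[u,\infty)|\ge T/2$,
\item $u$, as a point of $\calB$, does not $\frac W{16}$-lag at any tick up to $t^*$,
\item $f_H(J)\le\lambda|J|/40$ for every interval $J\ni u$, and
\item $\Xi(u)\le1/100$.
\end{enumerate}
By Lemmas~\ref{lem:cover} and~\ref{lem:load}, these conditions exclude at most $T/2$, $16T/1000$, $80T/\lambda$, and $T/10$ ticks, respectively. So at least $T/4$ ticks are good.

\subsection{Trial correctness}

\begin{lemma}[Token Correctness]\label{lem:token}
In the setting of Section~\ref{sec:load}, condition on the triple of a token $y_0$ of $H$, and suppose that $u=u_{y_0}$ is good. There is an event of conditional probability at least $1/6$ on which the following holds: if $\calM$ occurs and $y_0$ is not confused at the root, then $H$ is reported.
\end{lemma}
\begin{proof}
All of the bad events below are defined by hash values and coins alone. We bound their probabilities without conditioning on $\calM$ or on confusion.

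We begin by counting the updates at which a running counter could have started. Fix a balanced update, with tick $t$. Call an update $o$, no later than this one, \emph{$a$-live} if $ac\ge t-t_o$, where $c$ counts the occurrences of its item from $o$ to the present. The $a$-live updates with $2^j\le c<2^{j+1}$ lie in $J=[t-a2^{j+1},t]$, and item $i$ supplies at most $2^j\one[f_i(J)\ge2^j]\le f_i(J)^2/2^j$ of them. By balance, for an integer $a\ge1$,
\begin{equation}\label{eq:live}
\text{the number of $a$-live updates is }O(a\lambda\sigma kT/W).
\end{equation}

\emph{The scout.} Let $N=N(u)$. Among the $N$ usable occurrences in the run of $u$, at most $N/2$ $2$-lag at a tick up to $u$. Call the first $\lceil N/4\rceil$ of the others \emph{candidates}. At each candidate, $y_0$ tries to start a scout with probability at least $1/N$. So it makes such an attempt with probability at least $1-e^{-1/4}>1/5$.

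Consider the first attempt. A scout in the slot must have started at a $2$-live update. At any one update, the expected number of attempts by other tokens is at most $\frac1T\sum_{d\le WT}\frac2d=O(\lambda/T)$, and each concerns slot $b_{y_0}$ with probability $O(\lambda/k)$. By~\eqref{eq:live}, another token blocks the attempt with probability $O(\lambda^3\sigma/W)=o(1)$.

Otherwise the slot now holds a scout of $y_0$. A new scout is not dropped in step 6 up to tick $u$, because the candidate does not lag. Neither is an older one, since it has survived up to the candidate and counts the same occurrences from then on. So either $H$ is reported or the count reaches at least $N/4$. If $u\ge t^*$, then (G1) and~\eqref{eq:queue} give $N\ge T/2$, and $H$ is reported. We may therefore assume that the scout becomes a record, with a count $c$ that satisfies $N/4\le c<T/16$.

\emph{The probes.} We show that, with probability $1-o(1)$, no probe of $y_0$ is blocked at a usable occurrence. By (G3), the expected number of marks made for $y_0$ in step 3 is at most $\sum_{I\ni u}q_If_H(I^*)=O(\lambda^9)$. Condition on one such mark, at a usable occurrence with tick $t$.

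Suppose that the slot holds a probe for $(y,J)$. Then $t\in J\cup J^+$, so $J$ is one of $O(\lambda)$ calm intervals. Also $u_y\in J$ and $b_y=b_{y_0}$. The probe started at a marked update that is $V$-live and is among the last $\theta_J-1$ occurrences of its item. Note that $q_J(\theta_J-1)\le\lambda^{-23}$. There are three cases.
\begin{itemize}
\item $y=y_0$. This has probability $O(\lambda^{-22})$.
\item $y\ne y_0$ is not confused at $J$. A record labeled $(J,g_y)$ existed, so on $\calM$ Lemma~\ref{lem:record} gives $f_y(J^*)\ge|J|/(4W)$. There are $O(W\sigma kT/|J|)$ such items. In expectation they have $O(W\sigma\lambda)=O(\lambda^7)$ tokens that are due in $J$ and use this slot. So the probability is $O(\lambda^{1+7-23})=O(\lambda^{-15})$.
\item $y\ne y_0$ is confused at $J$. By~\eqref{eq:live} there are $O(\lambda^3kT)$ possible starting updates. By Lemma~\ref{lem:confuse}, allowing also for $g_y=g_{y_0}$, the probability is at most
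$\sum_JO(\lambda^3kT)\cdot\frac{|J|}T\cdot q_J\cdot O(\frac\lambda k)\cdot2\lambda^{-220}=O(\lambda^{-208})$.
\end{itemize}
The total failure probability is $O(\lambda^{9-15})=o(1)$.

\emph{The value.} Suppose that no such probe is blocked, and follow the record for as long as it is not evicted. By Lemma~\ref{lem:record}(b) and (G3), its value never reaches the cap. While its interval is $J$, every usable occurrence marked for $(y_0,J)$ starts a probe. That probe adds $1/q_J$, unless it starts at one of the last $\theta_J-1$ occurrences of the period. Rounding loses $O(|J|/V)$. Sum~\eqref{eq:marks} over the periods and apply~\eqref{eq:queue}. On promotion to $I$ at the end of tick $t$, this gives
\begin{equation}\label{eq:value}
v\ge\tfrac14N+\tfrac12\nu(u,t]-O(|I|/V)\ge\tfrac14|\calB\cap[u,t]|-O(|I|/V).
\end{equation}
Here $r=t-u+1$ satisfies $|I|/2<r\le|I|$. By (G2), $|\calB\cap[u,t]|\ge16r/W>8|I|/W$. Hence $v\ge\frac18|\calB\cap[u,t]|\ge|I|/W$, and the record is not discarded.

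The bound~\eqref{eq:value} also holds at the end of the stream, with $t=\infty$. By (G1) the value is then at least $T/8-O(T/\lambda)\ge T/16$. It started below $T/16$, and $y_0$ is the only contributor, so $H$ is reported in step 5.

\emph{Eviction.} It remains to show that the record is unlikely to be evicted. Suppose that it has interval $I$ and class $w$. We claim that $u$ $\frac W{32w}$-lags in $\calB$ at a tick $t\le u+|I|$. If the record has not been promoted, then $w\ge W/2$ and we take $t=u$. Otherwise let $t$ be the tick of its last promotion. The value has not decreased since then, so $|\calB\cap[u,t]|\le8v<16w|I|/W<32wr/W$, as claimed.

Suppose now that it is evicted by a record with interval $I'$, so that $|I'|\ge|I|$. The current tick lies in both $I\cup I^+$ and $I'\cup I'^+$. The scout counted a balanced occurrence at most $2|I|$ ticks before $u$. That occurrence and $u$ both lie in $I'^*$. So $I'$ is calm, and $u$ is $w$-exposed to $I'$. There are $O(\lambda)$ possibilities for $I'$.

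Let $y$ be the latest contributor to the evicting record. It is a suspect for $I'$, and $g_y\equiv g_{y_0}\pmod{B_w}$. By Lemma~\ref{lem:record}(b) we have $y\ne y_0$, because $y_0$ is not confused and creates only one record. The congruence holds for some $w$ with probability at most $\lambda^3/k$, since the smallest $B_w$ divides the others. So by Lemma~\ref{lem:confuse}, the probability that such a $y$ exists and is confused at $I'$ is at most
\[O(\lambda)\cdot\lambda^{74}k\cdot\Bigl(\frac{\lambda^3}k\lambda^{-220}+\frac1{k\lambda^{300}}\Bigr)=o(1).\]
If $y$ is not confused, then on $\calM$ Lemma~\ref{lem:record}(b) gives $f_y(I'^*)\ge w|I'|/(4W)$ and $u_y\in E_y(I')$. The expected number of tokens that satisfy these two conditions and the congruence is at most $a_w(I')/B_w$. The sum over $w$ and $I'$ is at most $\Xi(u)\le1/100$.

Altogether the event has probability at least $\frac15-\frac1{100}-o(1)\ge\frac16$.
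\end{proof}

\begin{theorem}[Trial Correctness]\label{thm:trial}
Suppose that $F_2\le kT^2$. An item that occurs at least $T$ times is reported by its $T$th occurrence with probability at least $1/2000$. The expected number of distinct reported items that have frequency below $T/64$ is at most $k/\lambda^3$.
\end{theorem}
\begin{proof}
Fix the item $H$ and a clock as in Section~\ref{sec:load}. Let $X$ count the tokens of $H$ that have a good due tick, satisfy the event of Lemma~\ref{lem:token}, and are not confused at the root. Then $\E X\ge W(\frac1{4W}\cdot\frac16-\lambda^{-220})\ge\frac1{25}$. Also $X$ is at most the number of tokens of $H$ that are due in $\calB$, so $\E X^2\le2$ by pairwise independence. Hence $\Pr(X>0)\ge(\E X)^2/\E X^2\ge1/1250$. Accounting for $\calM$ and the clock gives the first claim.

For the second claim, fix any clock and consider the whole stream. Scouts report only items of frequency at least $T/16$. If a probe for $(y,I)$ reports, then $y$ is a suspect for $I$, and the cap gives $|I|\ge T/(16\lambda)$. On $\calM$, Lemma~\ref{lem:record} shows that $f_y\ge T/64$ unless $y$ is confused at $I$. There are $O(\lambda W)$ intervals this long, and Lemma~\ref{lem:confuse} applies to all of them because $F_2\le kT^2$. So the expected number of false reports is at most $O(\lambda^{6+74-220}k)+n\cdot n^{-2}\le k/\lambda^3$.
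\end{proof}

We now remove the need to know $F_2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We construct the estimates $\hat f_i$ first. We may assume that $\eps$ is a power of two, and that $\eps\ge n^{-1/2}$, since otherwise we can store $f$. Repeat each update $\Theta(W/\eps^2)$ times, with a large constant. This only rescales the problem.

Let $Z_t$ be the running maximum of $(\hat F^{(t)})^{1/2}$, and let $t_0$ be the first time at which $\|f^{(t)}\|_2\ge\frac\eps2\|f\|_2$. Split $[t_0,m]$ into $O(\log\frac1\eps)$ ranges in which the second moment at most doubles, and apply~\eqref{eq:track} at the end of each. With $O(\log n\log\frac1\eps)$ bits we get, with probability $0.99$, that $Z_t=(1\pm0.02)\|f^{(t)}\|_2$ for all $t\ge t_0$. Fix such an outcome.

\emph{Epoch} $e$ consists of the updates with $2^{e-1}<Z_t\le2^e$. Put $k=2^{12}/\eps^2$ and $T_e=\eps2^e/32$. On the updates of each epoch with $T_e\ge W$ we run $\Theta(\log k)$ fresh, independent copies of Trial$(k,T_e)$. We also keep a list of at most $5000k$ items, each with an exact counter. A reported item that is not on the list joins it, if there is room, with its counter at $0$. At the start of epoch $e$ we delete the items whose counters are below $T_e$. The estimate $\hat f_i$ is the final counter of $i$, or $0$ if $i$ is not on the list. Clearly $\hat f_i\le f_i$.

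Call an epoch \emph{relevant} if it contains a time $t\ge t_0$. There are $O(\log k)$ relevant epochs. In each of them $T_e\ge W$, and the stream up to the end of the epoch has second moment at most $kT_e^2$. So at most $k$ items survive the deletion, at most $k$ occur $T_e$ times in the epoch, and at most $4096k$ occur $T_e/64$ times. By Theorem~\ref{thm:trial}, a union bound, and Markov's inequality, with probability $0.9$ the following holds in all relevant epochs. Every item that occurs $T_e$ times is reported by then, and at most $k$ items that occur fewer than $T_e/64$ times are reported. In particular, the list does not overflow.

In that case an item loses at most $2T_e$ occurrences in a relevant epoch: $T_e$ through deletion and $T_e$ before it is reported. It has fewer than $\frac\eps2\|f\|_2$ occurrences before the first relevant epoch. Since $2^e\le2.04\|f\|_2$, the total loss is at most $\eps\|f\|_2$.

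To find the heavy hitters, run this with $\eps/8$ in place of $\eps$, and output the items with $\hat f_i\ge\frac34\eps Z_m$.

The list and the tracker take $O(k\lambda)$ bits. So do the $O(\log k)$ clocks, in both cases of Lemma~\ref{lem:clock}. By~\eqref{eq:space}, the rest takes $O(k\lambda+\sigma k\log k\log\lambda)$ bits. If $k\ge\lambda^3$, then $\sigma=O(1)$. Otherwise $\sigma\log k\log\lambda=O(\sqrt\lambda\log^2\lambda)=O(\lambda)$. In both cases the total is $O(k\lambda+k\log k\log\lambda)$.
\end{proof}

\begin{corollary}
The space bound of Theorem~\ref{thm:main} suffices to estimate $\|f\|_\infty$ within $\eps\sqrt{F_2}$, with probability at least $2/3$.
\end{corollary}
\begin{proof}
Output $\max_i\hat f_i$.
\end{proof}

\section{The clock}\label{sec:clock}

This section proves Lemma~\ref{lem:clock}. Both constructions follow one rule. Each update receives the current tick. After the update, any dyadic interval of length at most $WT$ that contains the current tick may \emph{fire}. If some do, the clock jumps to the first tick after the longest of them. The maximal fired intervals then partition the elapsed ticks, and they correspond to disjoint segments of the stream.

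\subsection{Large $k$}

For each of the $O(\lambda)$ intervals $I$ that contain the current tick, keep an AMS sketch of the updates in $I$. The sketches share their hash functions and take $O(\lambda^2)$ bits each, so that with probability $0.999$ every segment of the stream is estimated within a factor of two. Let $\Delta=4000kT/W$, and let $I$ fire when its estimate reaches $|I|\Delta$.

A fired interval has $F_2(I)\ge|I|\Delta/2$. By superadditivity, at most $2kT^2/\Delta=WT/2000$ ticks elapse. No interval fires before its last update, so every dyadic $I$ has $F_2(I)\le(\sqrt{2|I|\Delta}+1)^2=O(|I|\Delta)$. Any $2r+1$ consecutive ticks lie in $O(1)$ dyadic intervals of length $O(r)$. So every update is balanced, with $\sigma=O(1)$.

\subsection{Small $k$}

Now we can afford only $O(1)$ counters, and they must serve all scales at once. Let $D=\Theta(\lambda^{1/10})$ be a power of two. Choose a pairwise independent $\pi:[n]\to[D]$, 22-wise independent signs $s_i$, and independent uniform weights $\omega_1,\ldots,\omega_D\in[D]$. These take $O(\lambda)$ bits. Put $X(z)=\sum_i\omega_{\pi(i)}s_iz_i$. Part (b) of the next lemma adapts the chaining arguments of~\cite{sieve,bptree}.

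\begin{lemma}\label{lem:form}
\emph{(a)} For every $z\ne0$, $\Pr\bigl(|X(z)|<\|z\|_2/\sqrt{8D}\bigr)\le9/D$.
\emph{(b)} $\E\max\sum_jX(z_j)^2=O(D^4F_2)$, where the maximum is over the frequency vectors $z_1,z_2,\ldots$ of families of disjoint segments of the stream.
\end{lemma}
\begin{proof}
(a) Let $Y_b=\sum_{\pi(i)=b}s_iz_i$. The sum $\sum_bY_b^2$ has mean $\|z\|_2^2$ and variance at most $2\|z\|_2^4/D$. So with probability at least $1-8/D$, some $|Y_b|$ is at least $\|z\|_2/\sqrt{2D}$. Given the other weights, at most one value of $\omega_b$ makes $|X(z)|<|Y_b|/2$.

(b) Interpolate the vectors $f^{(t)}$ linearly, and parametrize the resulting path by its squared norm. Extend it as a constant to $[0,F]$, where $F<2F_2$ is a power of two. Its increment $z_J$ over an interval $J$ has $\|z_J\|_2^2\le|J|$. For dyadic $J$ with $|J|\ge1$, put $\xi_J=|X(z_J)|/(D\sqrt{|J|})$. Khintchine's inequality gives $\E\xi_J^{22}=O(1)$, so $\E\,\xi_J^2\one[\xi_J>D]=O(D^{-20})=O(\lambda^{-2})$.

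A segment of the stream corresponds to an interval $K$ with integer endpoints. Split $K$ into dyadic intervals $J$, with at most two of each length. Then
\[|X(z_K)|\le O(D^2\sqrt{|K|})+D\sum_J\xi_J\one[\xi_J>D]\sqrt{|J|}.\]
Square this, apply Cauchy--Schwarz to the $O(\lambda)$ terms, and sum over disjoint segments. The result is at most $O(D^4F)+O(\lambda D^2)\sum_{\text{all }J}|J|\,\xi_J^2\one[\xi_J>D]$. This bound does not depend on the segments, and its expectation is $O(D^4F)$.
\end{proof}

Maintain $X(f^{(t)})$ for $20$ independent copies of $X$. Let $\Delta=CD^4kT/W$ for a large constant $C$, and let $h_I=\lceil\sqrt{|I|\Delta}\rceil\ge D$. The interval $I$ fires when, in some copy, $\lfloor X(f^{(t)})/h_I\rfloor$ differs by at least $2$ from its value when the clock entered $I$. We store only this difference, which takes $O(1)$ bits per length and copy. The total space is $O(\lambda)$.

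The updates of a fired interval $I$ have $X^2\ge|I|\Delta$ in some copy. By Lemma~\ref{lem:form}(b), the expected number of elapsed ticks is $O(D^4kT^2/\Delta)=O(WT/C)$. Markov's inequality gives the bound on $t^*$.

A segment inside $I$ has $|X|\le6h_I$ in every copy. So, for a power of two $r\le WT$, a segment that spans at most $r+1$ ticks has $|X|\le24\sqrt{r\Delta}$ in every copy. Fix an update. For each such $r$, take the shortest segment that starts at this update and has norm greater than $24\sqrt{8Dr\Delta}$, if there is one. Take also the shortest such segment that ends at it. These $O(\lambda)$ segments are not random. By Lemma~\ref{lem:form}(a), with probability at least $1-O(\lambda)(9/D)^{20}\ge0.999$, each of them spans more than the corresponding $r+1$ ticks. In that case the updates within $r$ ticks of ours have second moment $O(Dr\Delta)$. For $r>WT$ this follows from $F_2\le kT^2$. So the update is balanced with $\sigma=O(D^5)=O(\sqrt\lambda)$, and Lemma~\ref{lem:clock} is proved.

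\section{Lower bound}\label{sec:lower}

Let the algorithm use $s$ bits. On a stream of $\lfloor\eps^{-2}\rfloor$ distinct items, it must output exactly those items. Counting the possible sets gives $s=\Omega(\eps^{-2}\log n)$. It remains to prove that $s=\Omega(\eps^{-2}\log\frac1\eps\log\log n)$, and for this we may assume that $1/\eps$ is large. At the cost of a constant factor in $s$, the memory includes the position in the stream, and the algorithm ignores all updates after the $n$th.

Notation starts afresh in this section, and information is measured in nats. We write $\Hel(P,Q)=\sum_a(\sqrt{P(a)}-\sqrt{Q(a)})^2$. Recall that $\sqrt\Hel$ is a metric, that $\Hel$ is jointly convex and does not increase under processing, and that $\Hel(P,Q)$ is at most each of $\|P-Q\|_1$, $\KL(P\|Q)$, and $\KL(Q\|P)$.

\subsection{The hard distribution}

Let $k=c/\eps^2$ for a small constant $c$, and let $R=\lceil128\ln k\rceil$. Let $L$ be the largest integer with $1000kR^2L^{2L}\le n$. Since $k\le n^{1-2\gamma}$, we have $\log L=\Theta(\log\log n)$.

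The stream is a sequence of \emph{windows}. Each window has an independent \emph{height} in $\{0,\ldots,L\}$, which is at least $j$ with probability $L^{-j}$. Cutting after every window of height at least $j$ gives the \emph{blocks of level $j$}. The blocks form a forest whose leaves, at level $0$, are the windows. The stream ends after $R$ blocks of level $L$, so it has $RL^L$ windows in expectation.

A \emph{source} of item $x$ in a block emits $x$ with probability $1/2$, independently, in each window of the block. For each item, a block of level $j$ receives an independent Poisson$(\mu_j)$ number of sources, where
\[\mu_0=kRL^L/n,\qquad\mu_j=\mu_0/L^{j+1}\quad(1\le j\le L).\]
These are the decoys. Each item also has an independent Poisson$(k/n)$ number of \emph{plants}. A plant chooses a uniformly random subset of the $R$ blocks of level $L$, and acts as a source in each of them. The emissions of a window are listed in sorted order.

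\begin{lemma}\label{lem:hard}
With probability at least $0.9$, the stream has length between $1$ and $n$, and every planted item has $f_i\ge\eps\sqrt{F_2}$.
\end{lemma}
\begin{proof}
Put $K=kR^2L^{2L}\le n/1000$. In each window, the expected number of sources and plants of an item is at most $3\mu_0$. So the expected length is at most $3K$.

To bound $F_2$, let every source and plant always emit. Given the heights, a frequency is then a weighted sum of independent Poisson variables. A block of level $j$ has mean squared length at most $2L^{2j}$, and there are $RL^{L-j}$ of them in expectation. Summed over the items, the variances have expectation at most $K$ from level $0$, at most $2K/L$ from each other level, and at most $2K$ from the plants. The squared means contribute at most $n(3\mu_0)^2\cdot2R^2L^{2L}=18K^2/n\le K$. So $F_2\le600K$ with probability at least $0.99$.

In each block of level $L$, independently, a plant emits at least $L^L/4$ times with probability at least $1/8$. By Chernoff's bound it emits at least $RL^L/64$ times in all, except with probability $e^{-R/64}\le k^{-2}$. There are $k$ plants in expectation, and none with probability $e^{-k}$. Finally, $RL^L/64\ge\eps\sqrt{600K}$ if $c$ is small.
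\end{proof}

We can therefore fix the random oracle so that, with probability at least $1/2$, the output has at most $4/\eps^2$ items and includes all planted ones. The algorithm may still toss fresh coins.

\subsection{The information budget}

Let $M_t$ be the memory after window $t$. The \emph{context} of a block $u$ consists of all heights, the plants with their subsets, the sources of the proper ancestors of $u$, and the memory at the start of $u$. Let $x\in[n]$ be uniform and independent of everything else. For a window $t$ in or after $u$, let $P_{u,t}$ be the law of $M_t$ given the context of $u$. Let $Q_{u,t}$ be the same law when $u$ is given one more source of $x$. The two laws have the same support. We omit $t$ when it is the last window of $u$. Define
\[\kappa(u,t)=\E\,\KL(Q_{u,t}\|P_{u,t}),\qquad\rho(u)=\E\,\KL(P_u\|Q_u),\qquad h(u)=\E\,\Hel(P_u,Q_u),\]
where the expectations are over $x$ and the context, given the heights. None of these quantities depends on the height of window $t$ or of any later window. In other words, the algorithm cannot tell that a block is about to end.

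Let $\kappa_j$, $\rho_j$, and $h_j$ be the expected sums of $\kappa(u)$, $\rho(u)$, and $h(u)$ over the blocks of level $j$. A descendant of a block $I$ is \emph{early} if it does not lie in the last child of $I$. For $i<j$ put
\[p_{ij}=L^{j-i}\,\E\sum_{I\text{ of level }j}\ \ \sum_{\substack{u\text{ of level }i\\\text{early in }I}}\kappa(u,t_I),\]
where $t_I$ is the last window of $I$. This measures how well decoys are remembered long after they end.

\begin{lemma}[Information Budget]\label{lem:budget}
Every block $I$ of level $j$ has $\kappa(I)\le s/(n\mu_j)$. Moreover,
\[\rho_0\le\frac{2s}k,\qquad\sum_{j=1}^L\kappa_j\le\frac{Ls}k,\qquad\sum_{1\le i<j\le L}p_{ij}\le\frac{Ls}k.\]
\end{lemma}
\begin{proof}
Let $D=(D_a)_{a\in[n]}$ be independent Poisson$(\mu)$ variables, and let $M$ be a randomized function of $D$. Let $P$ be the law of $M$, and let $Q_a$ be its law when $D_a$ is increased by one. Then $\ell_a:=Q_a/P$ satisfies $\E[D_a\mid M]=\mu\ell_a(M)$. Apply the inequality $\KL(\nu\|\nu_0)\ge\E_\nu\phi-\ln\E_{\nu_0}e^\phi$ to the posterior and prior laws of $D$, with $\phi=\sum_aD_a\ln\ell_a(M)$. Averaging over $M$ gives
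\[I(M;D)\ge\mu\sum_a\E[\ell_a\ln\ell_a-\ell_a+1]=\mu\sum_a\KL(Q_a\|P).\]

Now fix the heights and a window $t$. Reveal the plants. Then go in preorder through the blocks that start by window $t$, and for each one reveal its starting memory and then its sources. The sources of $u$ are independent of everything revealed before them. Their joint law with $M_t$ depends on that information only through the context of $u$. The chain rule therefore gives
\begin{equation}\label{eq:budget}
\sum_un\mu_{\mathrm{level}(u)}\,\kappa(u,t)\le s.
\end{equation}
This includes the first claim.

Sum~\eqref{eq:budget} over the windows $t$ and take expectations. The right side becomes $sRL^L$. If $Z_t\ge0$ is determined by the heights before $t$, then
\[\E\sum_tZ_t=L^j\,\E\sum_{t\text{ ends a block of level }j}Z_t.\]
Apply this to the term in which $u$ is the block of level $j$ that contains $t$. That term contributes $n\mu_jL^j\kappa_j$. Next apply it to the terms in which $u$ has level $i$ and its lowest common ancestor with $t$ has level $j>i$. They contribute $n\mu_iL^ip_{ij}$. All of these families of terms are disjoint. Since $n\mu_0=kRL^L$ and $n\mu_jL^j=kRL^{L-1}$ for $j\ge1$, we obtain the two sums and $\kappa_0\le s/k$.

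Finally, an additional source in a single window is silent with probability $1/2$, so $\ell=Q_u/P_u\ge1/2$ at level $0$. For such $\ell$ we have $\ell-1-\ln\ell\le2(\ell\ln\ell-\ell+1)$, by comparing second derivatives. Hence $\rho_0\le2\kappa_0$.
\end{proof}

\subsection{Comparing two scales}

Part (c) of the next lemma is the main step. Part (b) is a variant of a known inequality from the study of set disjointness~\cite{jayram}.

\begin{lemma}[Two Scales]\label{lem:scales}
Let $I$ be a block of level $j$ with last window $t$. Let $u_1,\ldots,u_N$ be its descendants of level $i<j$, in order. Then
\begin{enumerate}[(a)]
\item $\delta(I):=\sum_v\rho(u_v)-\rho(I)\ge0$,
\item $h(I)\le36\sum_vh(u_v)$, and
\item for all $A\ge e^2$ and $0\le N'\le N$,
\[h(I)=O\Bigl(\frac{\kappa(I)}{\ln A}+A\,\delta(I)+AN'\sum_{v\le N'}\kappa(u_v,t)+A\sum_{v>N'}\rho(u_v)\Bigr).\]
\end{enumerate}
\end{lemma}
\begin{proof}
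Condition on $x$ and the context of $I$. The claims are linear, so it is enough to prove their conditional versions, for which we use the same notation.

The \emph{transcript} lists, for $v=1,\ldots,N$ in turn, the context of $u_v$ and the memory at the end of $u_v$. Let $\PP$ be its law, and let $\QQ$ be its law when $I$ has one more source of $x$. Expectations are under $\PP$. Let $\ell_v$ be the ratio $Q_{u_v}/P_{u_v}$, evaluated at the memory after $u_v$, and let $\Lambda_v=\ell_1\cdots\ell_v$. A source in $I$ behaves like separate sources in $u_1,\ldots,u_N$. So $\Lambda_v$ is a positive martingale, and $\Lambda_N$ is the density of $\QQ$. The ratio $Q_I/P_I$, evaluated at $M_t$, is $\ell=\E[\Lambda_N\mid M_t]$. The variable $z=\Lambda_N/\ell$ has mean one, and
\begin{equation}\label{eq:delta}
\delta(I)=\E[-\ln z]=\E[z-1-\ln z]\ge0.
\end{equation}
This proves (a).

For $A\ge1$, let $\tau$ be the first $v$ with $\Lambda_v>4A$, or $\infty$ if there is none. Let $\QQ_v$ be the law of the transcript when the additional source is active only in $u_1,\ldots,u_{\min(v,\tau)}$. Its density is $\Lambda_{\min(v,\tau)}$, and $\QQ_0=\PP$. Put $\beta=\QQ(\tau\le N)=\QQ_N(\tau\le N)$. The laws $\QQ_N$ and $\QQ$ agree off this event, so
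\begin{equation}\label{eq:stop}
\Hel(\QQ_N,\QQ)\le2\beta.
\end{equation}

For (b), take $A=1$. Given the past, $\sqrt{\ell_v}$ has mean $1-\frac12\Hel(P_{u_v},Q_{u_v})$. Hence
\[\Hel(\PP,\QQ_N)=2-2\,\E\sqrt{\Lambda_{\min(N,\tau)}}=\sum_v\E\bigl[\one[\tau\ge v]\sqrt{\Lambda_{v-1}}\,\Hel(P_{u_v},Q_{u_v})\bigr]\le2\sum_vh(u_v).\]
Since $(\sqrt\Lambda-1)^2\ge\Lambda/4$ for $\Lambda>4$, we also have $\beta\le4\Hel(\PP,\QQ_N)$. By~\eqref{eq:stop} and the triangle inequality, $h(I)\le\Hel(\PP,\QQ)\le18\Hel(\PP,\QQ_N)$. This proves (b).

For (c), we first bound $\beta$. Under $\QQ$, the sequence $1/\Lambda_v$ is a martingale. So, given $\tau\le N$, Markov's inequality shows that $\Lambda_N>2A$ with probability at least $1/2$. Therefore
\[\beta/2\le\QQ(\ell>A)+\QQ(\ell\le A,\ z>2).\]
The first term is at most $\kappa(I)/(\ln A-1)$, because $\kappa(I)=\E[\ell\ln\ell-\ell+1]$ and the integrand is nonnegative. The second is at most $A\,\E[z\one[z>2]]$. This is at most $7A\,\delta(I)$ by~\eqref{eq:delta}, since $z\le7(z-1-\ln z)$ for $z\ge2$. With~\eqref{eq:stop}, this accounts for the first two terms of (c).

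It remains to compare $\QQ_0$ with $\QQ_N$. Let $\bar\QQ_v$ be the law of $M_t$ under $\QQ_v$. The laws $\QQ_{v-1}$ and $\QQ_v$ agree up to the context of $u_v$, and they agree entirely if $\tau<v$. Otherwise their density so far is at most $4A$, and their conditional laws of $M_t$ are $P_{u_v,t}$ and $Q_{u_v,t}$. By convexity, $\Hel(\bar\QQ_{v-1},\bar\QQ_v)\le4A\,\kappa(u_v,t)$. The triangle inequality and Cauchy--Schwarz give
\[\Hel(\bar\QQ_0,\bar\QQ_{N'})\le4AN'\sum_{v\le N'}\kappa(u_v,t).\]
Likewise, $\QQ_{N'}$ and $\QQ_N$ agree through $u_{N'}$, and they differ afterward only if their density at that point is at most $4A$. The former continues as $\PP$ does. Bound the $\Hel$-distance between the two continuations by their $\KL$ divergence, with that of $\PP$ as the first argument. The chain rule then gives $\Hel(\QQ_{N'},\QQ_N)\le4A\sum_{v>N'}\rho(u_v)$. The triangle inequality completes the proof.
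\end{proof}

\begin{lemma}\label{lem:small}
$h_L=O\bigl(s/(k\log L)\bigr)$.
\end{lemma}
\begin{proof}
By Lemmas~\ref{lem:budget} and~\ref{lem:scales}, we have $2s/k\ge\rho_0\ge\rho_1\ge\cdots\ge\rho_L\ge0$, and $h_L\le36h_j$ for every $j$.

Fix $1\le i<j\le L$. The number $N$ of descendants of level $i$ of a block of level $j$ is geometric with mean $L^{j-i}$. It exceeds $2L^{j-i}\ln L$ with probability $O(L^{-2})$. For such long blocks we use $h(I)\le\kappa(I)\le s/(n\mu_j)$. Their contribution to $h_j$ is $O(RL^{L-j}\cdot L^{-2}\cdot s/(n\mu_j))=O(s/(kL))$.

To the other blocks we apply Lemma~\ref{lem:scales}(c), with $N'$ the number of early descendants. A block of level $j-1$ is a last child with probability $1/L$, independently of all heights before its last window. So the sums $\sum_{v>N'}\rho(u_v)$ total at most $\rho_i/L$ in expectation. Thus
\[h_L=O\Bigl(\frac{\kappa_j}{\ln A}+A(\rho_i-\rho_j)+A\,p_{ij}\ln L+\frac{As}{kL}\Bigr).\]

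Let $d=\lfloor\sqrt L\rfloor$. Choose $j$ uniformly from $\{d+1,\ldots,L\}$, and $j-i$ uniformly from $\{1,\ldots,d\}$. By Lemma~\ref{lem:budget}, the average of $\kappa_j$ is $O(s/k)$, and the average of $p_{ij}$ is $O(s/(k\sqrt L))$. By telescoping, the average of $\rho_i-\rho_j$ is $O(d\rho_0/L)=O(s/(k\sqrt L))$. Take $A=L^{1/4}$.
\end{proof}

\subsection{Finding every plant}

\begin{lemma}\label{lem:large}
$h_L=\Omega(\log k)$.
\end{lemma}
\begin{proof}
Consider adding one more plant of $x$, with its own random subset. Condition on $x$, the heights, and the original plants. The addition multiplies the law of the memory states at the ends of the $R$ blocks of level $L$ by
\[\Lambda=\prod_{r=1}^R\frac{1+\ell_r}2,\]
where $\ell_r$ is the ratio $Q_u/P_u$ for the $r$th block $u$. For $z=(1+\ell)/2$ we have $z-1-\ln z\le(z-1)^2/z\le(\sqrt\ell-1)^2$. Hence $\E[-\ln\Lambda]\le h_L$. Since $\E\max(\ln\Lambda,0)\le\E\Lambda=1$, Markov's inequality shows that $\Lambda\ge e^{-10(h_L+1)}$ with probability at least $0.9$.

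Let $\mathcal E$ be the event that the output includes the items of all original plants and does not include $x$. Without the additional plant, $\Pr(\mathcal E)\ge\frac12-\frac4{\eps^2n}\ge0.4$. With it, $\mathcal E$ has probability
\[p=\E[\Lambda\one_{\mathcal E}]\ge0.3\,e^{-10(h_L+1)}.\]

The plants form a Poisson process $S$ of total intensity $k$. Mecke's formula~\cite[Theorem 4.1]{lp} states that $\E\sum_{\xi\in S}F(\xi,S)=k\,\E F(\xi',S+\xi')$ for $F\ge0$, where $\xi'$ is an independent random plant. So $kp$ is the expected number of plants whose item is missed while the items of all other plants are output. There is never more than one such plant. Thus $kp\le1$, and $h_L\ge\frac1{10}\ln(0.3k)-1$.
\end{proof}

Lemmas~\ref{lem:small} and~\ref{lem:large} give $s=\Omega(k\log k\log L)=\Omega(\eps^{-2}\log\frac1\eps\log\log n)$. This completes the proof of Theorem~\ref{thm:lower}.

\end{document}
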